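\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\setlist[enumerate,1]{label={\rm(\roman*)}}

\title{Chow groups of cubic fourfolds are finite-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Chow groups of every smooth complex cubic fourfold are finite-dimensional in the sense of Kimura: all sufficiently long alternating exterior products of cycles vanish. The same is proved for zero-cycles on projective K3 surfaces, on Fano varieties of lines, and on smooth projective moduli spaces of stable objects attached to K3 surfaces and cubic fourfolds.
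\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The only part of the Chow ring of a smooth complex cubic fourfold $X\subset\PP^5$ that escapes cohomology is the group $\CH_1(X)_{\hom}$ of one-cycles of degree zero. Like the group of zero-cycles on a K3 surface, it is too large to be parametrised by a variety, as Mumford's method \cite{Mu} shows. Kimura \cite{Ki} proposed to measure Chow groups by their exterior and symmetric powers instead, and conjectured that in this sense they are always finite-dimensional.

\subsection{} Our main purpose is to prove this for cubic fourfolds. Throughout, varieties are complex and Chow groups have rational coefficients. For classes $a_1,\dots,a_k$ on a smooth projective variety $Y$, put
$$
a_1\wedge\dots\wedge a_k\coloneqq\sum_{\sigma\in\fS_k}\sgn(\sigma)\,a_{\sigma(1)}\times\dots\times a_{\sigma(k)}\in\CH^\ast(Y^k).
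$$
We call a subspace $A\subset\CH^\ast(Y)$ \emph{evenly finite} if for some $k$, and then for all larger $k$, this class is zero for all $a_1,\dots,a_k\in A$. When $Y$ has no odd cohomology, Kimura's conjecture predicts that all of $\CH^\ast(Y)$ is evenly finite.

\begin{thm}\label{thm:cubic}
There is an integer $N$ such that for every smooth cubic fourfold $X$ and all $a_1,\dots,a_N\in\CH^\ast(X)$ one has
$$a_1\wedge\dots\wedge a_N=0\quad\text{in }\CH^\ast(X^N).$$
\end{thm}

Such a vanishing was known for special cubics whose motive can be built from abelian varieties, for instance for triple covers of $\PP^4$ branched along a cubic threefold \cite{La1}. We know of no earlier result that applies to the very general cubic fourfold.

\subsection{} The method also covers K3 surfaces, and from there and from cubic fourfolds the property spreads to hyperk\"ahler manifolds of arbitrarily large dimension. By a \emph{moduli space} we mean a smooth projective moduli space of Bridgeland stable objects, for a primitive Mukai vector and a generic stability condition, in the derived category of a K3 surface or in the Kuznetsov component of a smooth cubic fourfold. The second kind provides infinitely many locally complete families of polarised hyperk\"ahler manifolds \cite{BLMNPS}.

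\begin{thm}\label{thm:hk}
Let $M$ be a projective K3 surface, the Fano variety of lines on a smooth cubic fourfold, or a moduli space. Then $\CH_0(M)$ is evenly finite. In other words, for $k$ large and arbitrary points $x_1,\dots,x_k\in M$,
$$\sum_{\sigma\in\fS_k}\sgn(\sigma)\,[(x_{\sigma(1)},\dots,x_{\sigma(k)})]=0\quad\text{in }\CH_0(M^k).$$
\end{thm}

For K3 surfaces, the earlier results again concern special families. The motive is known to be finite-dimensional for Picard number at least $19$ by Pedrini \cite{Pe}, in infinitely many families of Picard number $16$ by Floccari and Fu \cite{FF}, and for certain surfaces with an automorphism of order three by Bolognesi and Laterveer \cite{BL}. Voisin \cite{V2} conjectured that $a_1\wedge a_2=0$ for any two zero-cycles of degree zero. She proved it for Kummer surfaces and for double planes branched along two cubics; see \cite{La2} for more cases.

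\begin{remark}
Both theorems are about Chow groups. We do not prove the stronger conjecture that the Chow \emph{motives} are finite-dimensional, which for cubic fourfolds is open, \textit{cf.}\ \cite[Section~6]{MR}. Nor do we obtain Voisin's optimal bound; see Remark~\ref{rem:final}.
\end{remark}

The proof of Theorem~\ref{thm:cubic} has two parts. Every one-cycle of degree zero on $X$ is a combination of lines meeting any prescribed curve $Z\subset X$. If the Hessian of $X$ has corank at least two along $Z$, these lines form a family of plane cubics. This moves the problem to elliptic surfaces. There, we regard points as vectors in a Clifford algebra and show that an alternating product of anti-invariant zero-cycles only depends on the fibres involved and on the Clifford product of the vectors. The products sweep out a variety with so many rational curves that one of the points can be moved into a singular fibre.

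\section{Finite-dimensional Chow groups}

According to the conjecture of Kimura and O'Sullivan, the motive of a smooth projective variety $Y$ is the sum of two motives, of which one has a vanishing exterior power and the other a vanishing symmetric power \cite{Ki}. The Chow groups of the first summand are evenly finite. For a surface they contain the Albanese kernel. In any dimension, we write $T(Y)\subset\CH_0(Y)_{\hom}$ for this kernel.

\begin{ex}\label{ex:curves}
The conjecture holds for abelian varieties and for products of curves \cite{Ki}. So $T(Y)$ is evenly finite if $Y$ is an abelian surface or a product of two curves, although as a vector space it usually has uncountable dimension.
\end{ex}

\subsection{} The formal properties of finite-dimensional motives established in \cite{Ki} have the following counterparts for groups of cycles.

\begin{lem}\label{lem:formal}
Let $A,A'\subset\CH^\ast(Y)$ and $B\subset\CH^\ast(Y')$ be evenly finite. Then so are
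\begin{enumerate}
\item the image of $A$ under any correspondence,
\item the sum $A+A'$,
\item the span of all exterior products $a\times b$ with $a\in A$, $b\in B$, and the span of all intersection products $a\cdot a'$ with $a\in A$, $a'\in A'$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $k$-fold alternating products vanish on $A$, and $l$-fold ones on $A'$ and $B$. For (i), apply the $k$-th exterior self-product of the correspondence. For (ii), note that among $k+l-1$ elements of $A\cup A'$ there are $k$ in $A$ or $l$ in $A'$.

For (iii), take $m>kl$. The products $a_1\times\dots\times a_m$ with $a_i\in A$ span a representation of $\fS_m$ whose restriction to $\fS_k$ does not contain the sign character. By the branching rule, the Young diagrams of its constituents have fewer than $k$ rows. For $B$ they have fewer than $l$ rows. The sign character occurs in a tensor product of two irreducible representations only if their diagrams are transposed to each other, which $m>kl$ excludes. This proves the first assertion, and the second follows by restriction to the diagonal and (i).
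\end{proof}

Two more facts will be used repeatedly.

First, a correspondence between groups of zero-cycles respects Albanese kernels, by the universal property of the Albanese variety. In particular, a dominant generically finite rational map $Y'\dashrightarrow Y$ induces a surjection $T(Y')\to T(Y)$.

The second is the \emph{specialisation principle}. Given a smooth projective family over a smooth irreducible base, a cycle class on the total space that vanishes on the very general fibre vanishes on every fibre; see \cite[Lemma~3.2]{V3}.

\subsection{}\label{sec:cubic} Let $X$ be a smooth cubic fourfold with hyperplane class $h$, let $F$ be its Fano variety of lines, and let $p\colon P\to F$ and $q\colon P\to X$ be the projections from the universal line. They induce
$$\varphi=q_\ast p^\ast\colon\CH_0(F)\to\CH_1(X)\quad\text{and}\quad\psi=p_\ast q^\ast\colon\CH_1(X)\to\CH^2(F).$$
For a general line $L$, the class $\psi[L]$ is that of the surface $F_L\subset F$ of lines meeting $L$. We refer to \cite{H2} for the geometry of $X$ and $F$, and need the following results.

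\begin{enumerate}
\item For $i\ne3$ the group $\CH^i(X)$ injects into cohomology, the case $i=2$ being due to Bloch and Srinivas \cite{BS}. The group $\CH^3(X)=\CH_1(X)$ is spanned by lines \cite{Sh}. As $F$ is simply connected, this gives
\begin{equation}\label{eqn:lines}
\CH_1(X)_{\hom}=\varphi(T(F)).
\end{equation}

\item Shen's relation for secant lines \cite{Sh} says that for all $a,b\in\CH_1(X)$,
\begin{equation}\label{eqn:secant}
\varphi(\psi(a)\cdot\psi(b))=3\deg(a)\deg(b)\,h^3-2\deg(b)\,a-2\deg(a)\,b.
\end{equation}
Here is the reason. By bilinearity and specialisation, it suffices to treat two general lines $L,L'$. They span a smooth cubic surface, on which exactly five lines meet both, and these five add up to $3h-2L-2L'$. Each counts once in $F_L\cap F_{L'}$, because $[F_L]^2$ has degree five \cite[Section~3]{V1}.

\item Let $c_F\in\CH_0(F)$ be the Beauville--Voisin class. If a plane cuts $X$ in three lines $L_0,L_1,L_2$, then by Shen and Vial \cite[Proposition~20.7]{SV}
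$$\psi[L_0]\cdot\psi[L_1]=6c_F+[L_2]-[L_0]-[L_1]\quad\text{in }\CH_0(F).$$
Adding the same formula with $L_1$ and $L_2$ exchanged, one finds
\begin{equation}\label{eqn:point}
2[L_0]=12c_F-\psi[L_0]\cdot\psi(h^3-[L_0]).
\end{equation}
A general line belongs to such a triangle, so by specialisation \eqref{eqn:point} holds for all lines.
\end{enumerate}

\section{Elliptic surfaces}

This section is independent of cubic fourfolds. Its aim is the following statement.

\begin{prop}\label{prop:ell}
If a smooth projective surface $Y$ is fibred in curves of genus at most one, then $T(Y)$ is evenly finite.
\end{prop}

\subsection{} Consider the graded ring
$$\Lambda=\bigoplus\Lambda_m\coloneqq\CC[t_1,t_2,t_3]/(t_1+t_2+t_3)$$
and the Clifford algebra $R$ over $\Lambda$ with generators $e_1,e_2,e_3$ and relations $e_i^2=t_i$ and $e_ie_j=-e_je_i$ for $i\ne j$. It is a free $\Lambda$-module of rank eight. On $V\coloneqq\bigoplus\CC e_i\subset R$, squaring is the pencil of quadratic forms
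$$Q\colon V\to\Lambda_1,\quad \textstyle\sum\xi_ie_i\mapsto\sum\xi_i^2t_i.$$
For $v=\sum\xi_ie_i$ and $w=\sum\eta_ie_i$ one has
\begin{equation}\label{eqn:product}
vw=\sum_i\xi_i\eta_it_i+\sum_{i<j}(\xi_i\eta_j-\xi_j\eta_i)\,e_ie_j.
\end{equation}

Call $\ell\in\Lambda_1$ \emph{admissible} if it is not a multiple of any $t_i$. Call a tuple $(\ell_1,\dots,\ell_k)$ admissible if its entries are admissible and pairwise non-proportional. For admissible $\ell=at_1+bt_2$, the affine curve $E_\ell^\circ\coloneqq Q^{-1}(\ell)$ has as its closure the smooth curve of genus one
\begin{equation}\label{eqn:E}
E_\ell\subset\PP^3,\qquad \xi_1^2-\xi_3^2=az^2,\quad \xi_2^2-\xi_3^2=bz^2.
\end{equation}
The involution $v\mapsto-v$ fixes the four points with $z=0$, so it is the inversion if one of them is taken as origin. Its quotient is a smooth conic in $\PP(V)$ passing through the four base points of the pencil. We write $\{v\}\coloneqq[v]-[-v]\in\CH_0(E_\ell)$.

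For even $k=2m$, a product of $k$ vectors lies in
$$R_k\coloneqq\Lambda_m\oplus\Lambda_{m-1}e_2e_3\oplus\Lambda_{m-1}e_3e_1\oplus\Lambda_{m-1}e_1e_2.$$
Let $r\mapsto\bar r$ be the $\Lambda$-linear anti-automorphism of $R$ fixing $V$. Then $\Nm(r)\coloneqq r\bar r$ is the quadratic map
$$\Nm\colon R_k\to\Lambda_k,\quad(r_0,r_1,r_2,r_3)\mapsto r_0^2+t_2t_3r_1^2+t_3t_1r_2^2+t_1t_2r_3^2,$$
and $\Nm(v_1\cdots v_k)=Q(v_1)\cdots Q(v_k)$. Note that
\begin{equation}\label{eqn:dims}
\dim R_k=2k+1\quad\text{and}\quad\dim\Lambda_k=k+1.
\end{equation}

\begin{lem}\label{lem:factor}
Let $k$ be even, let $(\ell_1,\dots,\ell_k)$ be admissible, and let $u_j,v_j\in E^\circ_{\ell_j}$.
\begin{enumerate}
\item If $u_1\cdots u_k=v_1\cdots v_k$, then $u_j=\pm v_j$ for all $j$, with an even number of minus signs.
\item The map $\Nm\colon R_k\to\Lambda_k$ is a submersion at $v_1\cdots v_k$.
\end{enumerate}
\end{lem}

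\begin{proof}
(i) Choose a homomorphism $\Lambda\to\CC$ whose kernel meets $\Lambda_1$ exactly in $\CC\ell_1$. In $R\otimes_\Lambda\CC$ we have $v_1^2=0$, while $u_j$ and $v_j$ are units for $j>1$. Multiplying the given equation on the left by $v_1$ therefore yields $v_1u_1=0$ in this algebra. By \eqref{eqn:product} the vectors $u_1$ and $v_1$ are proportional, and $Q(u_1)=Q(v_1)$ forces $u_1=\pm v_1$. Since $v_1^2=\ell_1$, the element $v_1$ is not a zero divisor in $R$. Cancel it and repeat the argument, which is not affected by an overall sign. In the end, the signs multiply to one.

(ii) The map $Q$ is a submersion at each $v_j$. So the image of the differential of $(v_1,\dots,v_k)\mapsto\prod Q(v_j)$ contains $\Lambda_1\cdot\prod_{i\ne j}\ell_i$ for all $j$. The $k$ products $\prod_{i\ne j}\ell_i$ form a basis of $\Lambda_{k-1}$, hence this image is $\Lambda_k$.
\end{proof}

Thus a product determines its factors once the order of the $\ell_j$ is prescribed. The next lemma describes what happens when the order is changed. The exchange itself is a refactorisation of the kind known from discrete integrable systems, \textit{cf.}\ Adler's recutting of polygons \cite{Ad}. What matters here is its effect on zero-cycles.

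\begin{lem}\label{lem:exchange}
For admissible $(\ell,\ell')$, the surface $(E_\ell\times E_{\ell'})/\pm$ has a birational involution $\rho\colon\pm(v,w)\mapsto\pm(v',w')$ such that for general $(v,w)$
$$vw=w'v'\ \text{ in }R\qquad\text{and}\qquad\{v'\}\times\{w'\}=-\{v\}\times\{w\}\ \text{ in }\CH_0(E_\ell\times E_{\ell'}).$$
It commutes with $(v,w)\mapsto(v,-w)$ and depends algebraically on $(\ell,\ell')$.
\end{lem}

\begin{proof}
A general pair $(v,w)$ spans a plane $\Pi\subset V$ such that the line $\PP(\Pi)$ avoids the four base points. Then $Q$ defines a double cover $\PP(\Pi)\to\PP(\Lambda_1)$. If $n_1,n_2\in\Pi$ represent its ramification points, then
$$Q(\alpha n_1+\beta n_2)=\alpha^2Q(n_1)+\beta^2Q(n_2).$$
The reflection $(\alpha,\beta)\mapsto(\alpha,-\beta)$ preserves $Q|_\Pi$ and is determined by $\Pi$ up to sign. Let $v',w'$ be the images of $v,w$. This defines the involution $\rho$, and the last assertion of the lemma is clear. The reflection preserves the first sum in \eqref{eqn:product} and changes the sign of the second, so $w'v'=vw$.

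Next we compute the action of $\rho$ on the holomorphic two-form. Choose $n_1,n_2$ locally as holomorphic functions of $\Pi$, and write $v=\alpha n_1+\beta n_2$ and $w=\gamma n_1+\delta n_2$. Then $(\alpha,\beta,\gamma,\delta,\Pi)$ are local coordinates on $V\times V$. A first-order deformation $\theta\colon\Pi\to V/\Pi$ of the plane moves $(v,w)$ by $(\theta(v),\theta(w))$ modulo $\Pi\times\Pi$. Hence the standard volume form of $V\times V$ equals
$$(\alpha\delta-\beta\gamma)\,d\alpha\wedge d\beta\wedge d\gamma\wedge d\delta\wedge\omega,$$
where $\omega$ is a local two-form on the space of planes. Changing the signs of $\beta$ and $\delta$ multiplies it by $-1$ and leaves $(Q(v),Q(w))$ unchanged. The holomorphic two-form on $E_\ell\times E_{\ell'}$ is the Poincar\'e residue of this volume form along a fibre of $(Q,Q)$. So $\rho$ acts on it by $-1$.

Consequently, $\rho$ is an anti-symplectic involution of the Kummer surface $K$ of $E_\ell\times E_{\ell'}$. The quotient $K/\rho$ is a rational or an Enriques surface, and so has no non-trivial zero-cycles of degree zero \cite{BKL}. Therefore $\rho$ acts by $-1$ on $\CH_0(K)_{\hom}$. Apply this to $[\pm(v,w)]-[\pm(v,-w)]$, whose pull-back to $E_\ell\times E_{\ell'}$ is $\{v\}\times\{w\}$.
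\end{proof}

\subsection{}\label{sec:model} Now let $C$ be a smooth projective curve of genus $g$, and let $\ell=at_1+bt_2$ with $a,b\in\CC(C)^\ast$ and $a/b$ non-constant. Let $C^\circ\subset C$ be the open set of points $x$ at which $a,b$ are regular and $\ell(x)$ is admissible. We denote by $Y\to C$ the relatively minimal elliptic surface with fibres $E_{\ell(x)}$ over $C^\circ$. The involution $v\mapsto-v$ extends to an involution $\iota$ of $Y$. For $y\in Y$ put $\{y\}\coloneqq[y]-[\iota(y)]$.

Fix an even integer $k$. We want to study the map
$$c\colon Y^k\to\CH_0(Y^k),\quad(y_1,\dots,y_k)\mapsto\{y_1\}\wedge\dots\wedge\{y_k\}.$$
It is induced by a correspondence, namely by a signed sum of graphs of automorphisms of $Y^k$.

For an effective divisor $D=x_1+\dots+x_k$ on $C^\circ$, write $\ell(D)\coloneqq\prod\ell(x_j)\in\Lambda_k$, and set
$$W'\coloneqq\{(D,r)\in(C^\circ)^{(k)}\times R_k\mid\Nm(r)=\ell(D)\}.$$
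Let $\Omega\subset Y^k$ be the open set of tuples of points $y_j=(x_j,v_j)$ with $x_j\in C^\circ$, with $(\ell(x_1),\dots,\ell(x_k))$ admissible, and with $v_j\in E^\circ_{\ell(x_j)}$. It is not empty, because $a/b$ is non-constant. Multiplication in $R$ defines
$$\mu\colon\Omega\to W',\quad(y_1,\dots,y_k)\mapsto(x_1+\dots+x_k,\ v_1\cdots v_k).$$
Let $W\subset W'$ be the closure of its image.

\begin{lem}\label{lem:W}\leavevmode
\begin{enumerate}
\item No irreducible component of\, $W'$ other than $W$ meets $\mu(\Omega)$.
\item There is a dense open set $U\subset W$ such that $\mu^{-1}(U)\to U$ is finite \'etale and $c$ is constant on its fibres.
\item Fix $x_1,\dots,x_k$ as in the definition of\, $\Omega$, with sum $D$. For very general $v_j\in E^\circ_{\ell(x_j)}$, no rational curve in $\Nm^{-1}(\ell(D))$ passes through $v_1\cdots v_k$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:factor}(i), $\mu$ has finite fibres, so $\dim W=2k$. By Lemma~\ref{lem:factor}(ii) and \eqref{eqn:dims}, the projection $W'\to C^{(k)}$ is smooth of relative dimension $k$ along $\mu(\Omega)$. This proves (i).

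Let $G\subset\{\pm1\}^k$ be the group of even sign changes. Both $\mu$ and $c$ factor through $\Omega/G$. For $i<k$, Lemma~\ref{lem:exchange} provides a birational involution of $\Omega/G$ which replaces
$$(x_i,v_i),(x_{i+1},v_{i+1})\qquad\text{by}\qquad(x_{i+1},v'_{i+1}),(x_i,v'_i).$$
It preserves $\mu$. It also preserves $c$ at general points, as the sign in Lemma~\ref{lem:exchange} cancels the sign of the transposition. By composing these involutions, we can lift each permutation $\sigma$ of the $x_j$ to a birational self-map $\rho_\sigma$ of $\Omega/G$ with the same two properties.

Now let $y\in\Omega/G$ be general and let $\mu(y')=\mu(y)$. For some $\sigma$, the points $y'$ and $\rho_\sigma(y)$ have the same image in $C^k$. They also have the same product, so they coincide by Lemma~\ref{lem:factor}(i). Hence $c(y')=c(y)$, and (ii) follows.

Finally, $v_1\cdots v_k$ is a smooth point of $\Nm^{-1}(\ell(D))$, and the unique component through it has dimension $k$. By Lemma~\ref{lem:factor}(i) this component is birational to $(\prod E_{\ell(x_j)})/G$. The holomorphic volume form of the abelian variety $\prod E_{\ell(x_j)}$ is $G$-invariant, so it descends to any resolution of the quotient. Thus the component is not uniruled, which is (iii).
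\end{proof}

\subsection{} Although the fibres of $W\to C^{(k)}$ are not uniruled, $W$ itself is for large $k$. As in Roitman's treatment of hypersurfaces of small degree \cite{Ro}, the curves are found by counting equations.

\begin{proof}[Proof of Proposition~\ref{prop:ell}]
By Lemma~\ref{lem:formal}(i), we may replace $Y$ by any surface that dominates it. If the fibres are rational, or if the fibration is isotrivial, we can take a product of two curves and use Example~\ref{ex:curves}.

Otherwise, after a finite base change, the generic fibre has an equation $\eta^2=u(u+a)(u+b)$ with $a/b$ non-constant. It is dominated by the curve \eqref{eqn:E} via $(u,\eta)=(\xi_3^2,\xi_1\xi_2\xi_3)$ on the chart $z=1$. So we may assume that $Y$ is the surface of Section~\ref{sec:model}. The quotient $Y/\iota$ is birationally ruled and thus has trivial Albanese kernel. Hence $\iota$ acts by $-1$ on $T(Y)$, and $T(Y)$ lies in the span of the classes $\{y\}$. It remains to show that $c=0$ for some $k$.

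The $j$-invariant of $Y\to C$ is non-constant, so it has a pole $x_0\in C$. The fibre over $x_0$ is a connected union of rational curves. Therefore,
\begin{equation}\label{eqn:cusp}
c(y_1,\dots,y_k)=0\quad\text{whenever some $y_j$ lies over }x_0.
\end{equation}

Choose an effective divisor $B=b_1+\dots+b_e$ on $C$ that bounds the poles of $a$ and $b$, and an even integer
$$k>g+e.$$
Let $D=x_1+\dots+x_k$ be general, and let $y=(x_j,v_j)_j$ be very general among the points of $\Omega$ over $(x_1,\dots,x_k)$. In particular, $D$ avoids $x_0$ and $B$, and $\mu(y)\in U$. Let $s_0\in H\coloneqq H^0(C,\mathcal O(D))$ be a section with divisor $D$.

\begin{claim}
There are a non-zero section $s_1\in H$ vanishing at $x_0$ and a rational map $\gamma\colon\PP^1\dashrightarrow W$, regular at $0$, such that $\gamma(0)=\mu(y)$ and $\gamma(\tau)$ lies over $\dv(s_0+\tau s_1)$.
\end{claim}

\begin{proof}
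The poles of the rational map $D'\mapsto\ell(D')$ from $C^{(k)}$ to $\Lambda_k$ are bounded by the sum of the divisors $b_i+C^{(k-1)}$, as one checks on $C^k$. These divisors cut out the hyperplanes $s(b_i)=0$ on $|D|=\PP(H)$. Trivialise the fibres of $\mathcal O(D)$ at the $b_i$, and put $\beta(s)\coloneqq\prod s(b_i)$. Then
$$\Phi(s)\coloneqq\beta(s)^2\,\ell(\dv s)$$
is a homogeneous polynomial map $H\to\Lambda_k$ of degree $2e$. The element $r_0\coloneqq\beta(s_0)\,v_1\cdots v_k$ satisfies $\Nm(r_0)=\Phi(s_0)$.

We look for $s_1\in H$ with $s_1(x_0)=0$ and for $r_1,\dots,r_e\in R_k$ such that
\begin{equation}\label{eqn:curve}
\Nm(r_0+\tau r_1+\dots+\tau^er_e)=\Phi(s_0+\tau s_1)
\end{equation}
identically in $\tau$. By Riemann--Roch and \eqref{eqn:dims}, there are at least $k-g+e(2k+1)$ unknowns. The coefficients of $\tau,\dots,\tau^{2e}$ give $2e(k+1)$ polynomial equations, which all hold at the origin. So the set of solutions has dimension at least
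$$k-g+e(2k+1)-2e(k+1)=k-g-e>0,$$
and we can pick a non-zero one. Write $r(\tau)=\sum\tau^ir_i$.

If $s_1$ were zero, then $r(\tau)/\beta(s_0)$ would be a non-constant rational curve in $\Nm^{-1}(\ell(D))$ through $v_1\cdots v_k$. This contradicts Lemma~\ref{lem:W}(iii), so $s_1\neq0$. By \eqref{eqn:curve},
$$\gamma(\tau)\coloneqq\Bigl(\dv(s_0+\tau s_1),\ \frac{r(\tau)}{\beta(s_0+\tau s_1)}\Bigr)$$
is a rational map to $W'$ with $\gamma(0)=\mu(y)$. Its image lies in $W$ by Lemma~\ref{lem:W}(i).
\end{proof}

Pull back the finite \'etale cover $\mu^{-1}(U)\to U$ along $\gamma$, take the connected component through $(0,y)$, and complete it to a smooth projective curve $\Gamma$. It comes with a finite morphism $f\colon\Gamma\to\PP^1$ and a morphism $\Gamma\to Y^k$. Composing the latter with $c$ gives a homomorphism $c_\Gamma\colon\CH_0(\Gamma)\to\CH_0(Y^k)$.

By Lemma~\ref{lem:W}(ii), we have $c_\Gamma(f^\ast[0])=\deg(f)\,c(y)$. On the other hand, every point of $\Gamma$ over $\infty$ maps to $\dv(s_1)\in C^{(k)}$, and this divisor contains $x_0$. So $c_\Gamma(f^\ast[\infty])=0$ by \eqref{eqn:cusp}. As $f^\ast[0]=f^\ast[\infty]$ in $\CH_0(\Gamma)$, we obtain $c(y)=0$.

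Specialising first the $v_j$ and then the $x_j$, we conclude that $c$ vanishes on all of $Y^k$.
\end{proof}

\begin{cor}\label{cor:K3}
The Albanese kernel of every smooth projective surface that is not of general type is evenly finite.
\end{cor}

\begin{proof}
Abelian surfaces are covered by Example~\ref{ex:curves}. All other such surfaces are dominated by a surface fibred in curves of genus at most one. For K3 surfaces this is the theorem of Bogomolov and Mumford, see \cite{MM} and \cite[Section~13.2]{H1}, and otherwise it follows from the classification of surfaces.
\end{proof}

\section{Cones in a cubic fourfold}

We return to a smooth cubic fourfold $X=V(f)$ and to the notation of Section~\ref{sec:cubic}. Applied to an integral curve $Z\subset X$, relation \eqref{eqn:secant} reads
\begin{equation}\label{eqn:Z}
\varphi(\psi[Z]\cdot\psi(a))=-2\deg(Z)\,a\qquad\text{for all }a\in\CH_1(X)_{\hom}.
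\end{equation}
So a one-cycle of degree zero can be recovered from a zero-cycle on the surface of lines meeting $Z$. For a general line $Z$, Huybrechts \cite[Theorem~1.1]{H3} identifies $\CH_1(X)_{\hom}$ in this way with the anti-invariant zero-cycles of that surface. It is of general type, and the lines through a general point of $Z$ form a curve of genus four. To apply Proposition~\ref{prop:ell}, we need a curve $Z$ along which these curves break up.

\subsection{} The curve will consist of vertices of cones over plane cubics. On a general cubic fourfold such cones were studied by Nesterov and Oberdieck \cite{NO}, as a source of elliptic curves in $F$.

\begin{lem}\label{lem:cones}
Every smooth cubic fourfold contains an integral curve $Z$ such that $\dim q^{-1}(Z)\le2$ and each two-dimensional component of $q^{-1}(Z)$ is birational to a surface fibred in curves of genus at most one.
\end{lem}

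\begin{proof}
Given $x\in X$, choose coordinates with $x=[1:0:\dots:0]$ and
$$f=x_0^2x_5+x_0f_2(x_1,\dots,x_5)+f_3(x_1,\dots,x_5).$$
Let $\bar f_2,\bar f_3$ be the restrictions of $f_2,f_3$ to $x_5=0$. The lines through $x$ are parametrised by $q^{-1}(x)=V(\bar f_2,\bar f_3)\subset\PP^3$.

We first recall why $q^{-1}(x)$ is a curve for all but finitely many $x$. If its dimension is larger, the lines through $x$ fill the tangent hyperplane section $V(x_0\bar f_2+\bar f_3)$, which is integral. This forces $\bar f_2=0$. After completing the square, $f$ is then invariant under $x_0\mapsto-x_0$. The point $x$ is the only isolated fixed point of this involution of $\PP^5$, and $X$ has only finitely many linear automorphisms.

Now consider the Hessian matrix of $f$, a symmetric $6\times6$ matrix of linear forms. Symmetric matrices of rank at most four form a cone of codimension three. So the Hessian has rank at most four on a subset of $\PP^5$ of dimension at least two, and hence along some integral curve $Z\subset X$.

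At $x$, the Hessian is proportional to the matrix of the quadratic form $\partial f/\partial x_0=2x_0x_5+f_2$, whose rank is $2+\operatorname{rk}\bar f_2$. For general $x\in Z$, the quadric $\bar f_2$ is therefore a product of two non-zero linear forms, and $q^{-1}(x)$ is a union of plane cubics. After resolution and Stein factorisation, this gives the assertion for the components that dominate $Z$. Any other two-dimensional component is a surface of degree at most three in $\PP^3$, for which a pencil of plane sections will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Take $Z$ as in Lemma~\ref{lem:cones}. The class $q^\ast[Z]\in\CH_2(P)$ is supported on $q^{-1}(Z)$. Hence
$$\psi[Z]=\sum_im_i\,\phi_{i\ast}[Y_i]$$
for finitely many morphisms $\phi_i\colon Y_i\to F$ from smooth projective surfaces fibred in curves of genus at most one. By \eqref{eqn:Z} and the projection formula, every $a\in\CH_1(X)_{\hom}$ satisfies
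$$-2\deg(Z)\,a=\sum_im_i\,\varphi\bigl(\phi_{i\ast}\phi_i^\ast\psi(a)\bigr).$$
Here $\phi_i^\ast\psi(a)\in T(Y_i)$, because of \eqref{eqn:lines} and because the correspondence $\phi_i^\ast\circ\psi\circ\varphi$ respects Albanese kernels. Thus
$$\CH_1(X)_{\hom}\subset\sum_i\varphi\bigl(\phi_{i\ast}T(Y_i)\bigr).$$
The right-hand side is evenly finite by Proposition~\ref{prop:ell} and Lemma~\ref{lem:formal}. Subspaces of finite dimension are trivially evenly finite, so $\CH_1(X)$ is evenly finite as well.

It remains to find a bound independent of $X$. Consider one cubic whose coefficients are algebraically independent over $\QQ$, and choose $k$ such that $[L_1]\wedge\dots\wedge[L_k]=0$ for all lines $L_j$ on it. This property is invariant under field automorphisms of $\CC$, so it holds for the very general cubic. The relative Fano variety over the space of smooth cubics is smooth with irreducible fibres. Applying the specialisation principle over its $k$-fold fibre product, we get the same vanishing for all lines on all smooth cubic fourfolds.

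Finally, lines span $\CH_1(X)$, and the remaining Chow groups together have dimension at most $b_0+b_2+b_4+b_8=26$. By the proof of Lemma~\ref{lem:formal}(ii), one can take $N=k+26$.
\end{proof}

\subsection{} On each of the higher-dimensional varieties in Theorem~\ref{thm:hk}, the class of a point is a polynomial in cycles that come from a cubic fourfold or a K3 surface. This is all that is needed.

\begin{proof}[Proof of Theorem~\ref{thm:hk}]
For a K3 surface $S$, the Albanese kernel has finite codimension in $\CH^\ast(S)$. So $\CH^\ast(S)$ is evenly finite by Corollary~\ref{cor:K3}.

For the Fano variety, \eqref{eqn:point} shows that $\CH_0(F)$ is spanned by $c_F$ and the products $\psi(a)\cdot\psi(b)$ with $a,b\in\CH_1(X)$. Now use Theorem~\ref{thm:cubic} and Lemma~\ref{lem:formal}.

Let $M$ be a moduli space of dimension $m>0$ of objects on $Y$, where $Y$ is a K3 surface or a cubic fourfold. Choose a Brauer--Severi variety $\pi\colon M'\to M$ such that there is a universal object $\mathcal E$ on $M'\times Y$. For $E\in M$, denote by $\mathcal H_E$ the complex on $M'$ with fibres $R\mathrm{Hom}(E,\mathcal E_t)$, $t\in M'$. Markman's formula for the diagonal \cite{Mk} holds in the Chow ring by Marian and Zhao \cite{MZ}; see \cite[Section~5]{FFZ} for Kuznetsov components. Restricted to a fibre of the first projection, it states that
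$$\pi^\ast[E]={\rm c}_m(-\mathcal H_E)\quad\text{in }\CH^m(M').$$

By Grothendieck--Riemann--Roch, each ${\rm ch}_i(\mathcal H_E)$ is the image of ${\rm ch}(E^\vee)\in\CH^\ast(Y)$ under a correspondence that does not depend on $E$. Since $\CH^\ast(Y)$ is evenly finite, all these classes lie in one evenly finite subspace $A\subset\CH^\ast(M')$. The Chern class ${\rm c}_m(-\mathcal H_E)$ is a combination of products of at most $m$ elements of $A$. By Lemma~\ref{lem:formal}, the space $\pi^\ast\CH_0(M)$ is therefore evenly finite. It is mapped onto $\CH_0(M)$ by the correspondence $\pi_\ast(\zeta\cdot{-})$, where $\zeta$ is any class of degree one on the fibres of $\pi$.
\end{proof}

\begin{remark}\label{rem:final}
The integer $k$ in Proposition~\ref{prop:ell} depends on the whole elliptic surface, of which $\CH_1(X)_{\hom}$ or $\CH_0(S)_{\hom}$ sees only a small summand. The argument does not isolate this summand, and so it does not reach the value $k=2$ predicted by Voisin.

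It is also confined to zero-cycles on powers of surfaces. For a K3 surface, Theorem~\ref{thm:hk} says precisely that the motive $\bigwedge^k\mathfrak h(S)$ has no zero-cycles for large $k$. Finite-dimensionality of $\mathfrak h(S)$ would require the vanishing of its Chow groups in all other dimensions as well.
\end{remark}

\end{document}
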